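\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}

\title[Generic irregularity]{Generic solutions of uniformly elliptic equations in dimension three are nowhere $C^{1,\alpha}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how much regularity survives in a fully nonlinear equation when convexity is dropped. Fix $\alpha\in(0,1)$ and a large ellipticity constant. We first show that in $\R^3$, for a Baire generic operator $F$ and a generic smooth $f$, the viscosity solution of $F(D^2u)=f$ is not $C^{1,\alpha}$ in any ball. We then show that every closed subset of the unit ball is the singular set of a solution of some equation $F(D^2u)=0$.
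\end{abstract}

\maketitle

\section{Introduction}

We study the Dirichlet problem
\begin{equation}\label{main}
F(D^2u)=f\quad\text{in }B_1\subset\R^d,\qquad u=g\quad\text{on }\partial B_1,
\end{equation}
with $f$ smooth and $g$ continuous. For $\Lambda>1$ let $\cA_\Lambda$ be the set of symmetric matrices $a$ with $\Lambda^{-1}I\le a\le\Lambda I$. Let $\cP^+_\Lambda(X)$ and $\cP^-_\Lambda(X)$ be the maximum and the minimum of $\tr(aX)$ over $\cA_\Lambda$. The only assumption on $F$ is
\begin{equation}\label{ell}
\cP^-_\Lambda(X-Y)\le F(X)-F(Y)\le\cP^+_\Lambda(X-Y).
\end{equation}
These operators form a separable, completely metrizable space $\cE_\Lambda$ under locally uniform convergence. Each of them is of Isaacs type, since
\begin{equation}\label{isaacs}
F(X)=\inf_Y\sup_{a\in\cA_\Lambda}\{\tr(aX)+F(Y)-\tr(aY)\}.
\end{equation}

The regularity of such equations matters in stochastic control and games, where a classical solution allows one to apply It\^o's formula and read off optimal strategies. With this motivation, Mou and Zhang \cite{MZ} considered Isaacs integro-PDEs whose ellipticity comes from the second order term. They obtained $C^{1,\alpha}$ estimates with a small $\alpha$ in general, and $C^{2,\alpha}$ estimates in the convex case. Both results are inherited from the local operator that appears under blow-up. The gap between them therefore leads back to a question about \eqref{main}: is the failure of higher regularity exceptional, or is it the rule?

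\medskip

Solutions of \eqref{main} are always $C^{1,\alpha_0}$ with $\alpha_0=\alpha_0(d,\Lambda)>0$. They are classical if $F$ is convex, if $\Lambda$ is close to $1$, or if $d=2$; see \cite{CC,Nir}. Nadirashvili and Vl\u adu\c t \cite{NV1} found the first nonclassical solution. The dimension was later lowered to five \cite{NTV}, where the H\"older exponent of the gradient can also be arbitrarily small \cite{NV3}. These examples are homogeneous functions of algebraic origin. In $\R^3$, homogeneous examples of degree two are excluded by Han, Nadirashvili and Yuan \cite{HNY}, and the existence of a nonclassical solution for $d=3,4$ is listed as open in \cite{Chu}. For $F\in C^1$, Armstrong, Silvestre and Smart \cite{ASS} proved that the singular set is closed and has dimension less than $d$; see \cite{GH} for some nondifferentiable operators. Chu \cite{Chu} showed that for $d\ge5$ this bound fails for general $F$, by realizing large compact nowhere dense singular sets. For linear equations with measurable coefficients in $\R^3$, there are counterexamples by Safonov \cite{Saf} and by Le, Sun and Tran \cite{LST}.

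\medskip

Our first result says that, already in dimension three, irregularity is the rule. The full statement is Theorem \ref{generic}.

\begin{theorem}\label{T1}
Let $d=3$ and $\alpha\in(0,1)$, and let $\Lambda$ be large depending on $\alpha$. For generic $F\in\cE_\Lambda$ and generic $f\in C^\infty(\overline{B_1})$, the viscosity solution of \eqref{main} does not belong to $C^{1,\alpha}(B)$ for any ball $B\subset B_1$.
\end{theorem}

Thus the $C^{1,\alpha_0}$ estimate describes the typical solution near every point, up to the value of the small exponent. By the results quoted above, the theorem is false for $d=2$ and for $\Lambda$ close to $1$. Our second result concerns $f=0$; see Theorem \ref{prescribed}.

\begin{theorem}\label{T2}
With $\alpha$ and $\Lambda$ as above, let $E\subset\overline{B_1}\subset\R^3$ be closed. There are $F\in\cE_\Lambda$ and a viscosity solution of $F(D^2u)=0$ in $B_2$ which is $C^\infty$ off $E$ and is not $C^{1,\alpha}$ near any point of $E$.
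\end{theorem}

Adding dummy variables gives solutions that are nowhere $C^{1,\alpha}$ in every dimension $d\ge3$, and Corollary \ref{nonlocal} gives such solutions for integro-PDEs. We prove genericity only for $d=3$. The constants $F(Y)-\tr(aY)$ in \eqref{isaacs} are unbounded, whereas the corresponding terms in \cite{MZ} are assumed bounded. So our examples do not decide the optimal exponent under that additional hypothesis.

\medskip

We use the criterion of \cite{NV1}: a function solves some uniformly elliptic equation if the differences of its Hessians are uniformly indefinite. Write $x=(z,t)\in\R^2\times\R$. Two families of functions have indefinite Hessian differences for elementary reasons: the functions $tx_1x_2-\Psi(z)$, and the partial Legendre transforms of $tp_1p_2+\Psi(p)$. Legendre transforms have produced singular solutions of non-uniformly elliptic equations before \cite{NV2,WY,MS}. Neither family is uniformly elliptic across scales, because the first concentrates on flat boxes and the second on long thin ones. In Section 3 we connect the two families. In Section 4 we alternate them so that the distortions cancel while the Hessian grows.

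In Section 5 we insert this structure into a given solution while changing $F$ very little. The Hessian is carried from its initial value to a remote region of matrix space, inside a thin tube along a level set of $F$. The axis of the tube is a fine helix, as in convex integration \cite{Gro}. The main theorems are deduced in Section 6.

\section{Notation and Preliminaries}

From now on $d=3$, and $\cS$ is the space of symmetric $3\times3$ matrices with the Euclidean norm. We write $[Du]_{\alpha;B}$ for the H\"older seminorm of $Du$ on $B$. The set $\{u:[Du]_{\alpha;B}>L\}$ is open under uniform convergence. If $\Lambda'<\Lambda$, then
\begin{equation}\label{gap}
\cP^+_\Lambda(X)\ge\cP^+_{\Lambda'}(X)+c|X|,\qquad\cP^-_\Lambda(X)\le\cP^-_{\Lambda'}(X)-c|X|
\end{equation}
for some $c>0$. Define the open cone
\[
\cO_\Lambda:=\{(X,m)\in\cS\times\R:\ \cP^-_\Lambda(X)<m<\cP^+_\Lambda(X)\},
\]
and write $X\in\cO_\Lambda$ for $(X,0)\in\cO_\Lambda$. By \eqref{gap}, $(X,\tr(aX))\in\cO_\Lambda$ whenever $X\ne0$, $a\in\cA_{\Lambda'}$ and $\Lambda'<\Lambda$. A matrix is \emph{indefinite} if it has eigenvalues of both signs. These matrices form the set $\cO_\infty$.

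\begin{definition}
Let $u,f$ be smooth. A pair of points $(x,y)$ is \emph{$\Lambda$-bad} if either
\begin{align*}
&x\ne y\ \text{ and }\ (D^2u(x)-D^2u(y),f(x)-f(y))\notin\cO_\Lambda,\quad\text{or}\\
&x=y\ \text{ and }\ (\partial_eD^2u(x),\partial_ef(x))\notin\cO_\Lambda\ \text{ for some }e\ne0.
\end{align*}
We call $(u,f)$ \emph{$\Lambda$-admissible} on a set if the set contains no $\Lambda$-bad pair. We omit $f$ when $f=0$, and omit $\Lambda$ when in addition $\Lambda=\infty$.
\end{definition}

Admissibility with $\Lambda=\infty$ is preserved by invertible linear changes of variables, by multiplication by nonzero constants, and by adding quadratic polynomials.

\begin{lemma}\label{limit}
Let $(x_n,y_n)\to(x,y)$ be $\Lambda_n$-bad for $(u_n,f_n)$, with $\Lambda_n\to\Lambda\le\infty$. If $u_n\to u$ in $C^3$ and $f_n\to f$ in $C^1$ near $x$ and $y$, then $(x,y)$ is $\Lambda$-bad for $(u,f)$.
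\end{lemma}

\begin{proof}
Pass to the limit in the definition. If $x=y$ and $x_n\ne y_n$, first divide by $|x_n-y_n|$.
\end{proof}

Consequently, on a compact set, $\Lambda$-admissibility implies $\Lambda'$-admissibility for some $\Lambda'<\Lambda$, and also $|D^2u(x)-D^2u(y)|\ge c|x-y|$.

\begin{lemma}\label{extend}
Let $\Sigma\subset\cS\times\R$ be nonempty, with differences of distinct points in $\cO_\Lambda$. Let $F\in\cE_{\Lambda'}$ with $\Lambda'<\Lambda$. There is $\tilde F\in\cE_\Lambda$ with $\tilde F(Y)=m$ for all $(Y,m)\in\Sigma$ and
\begin{equation}\label{close}
|\tilde F(X)-F(X)|\le\sup_{(Y,m)\in\Sigma}\big(|F(Y)-m|-c|X-Y|\big)^+,
\end{equation}
where $c$ is as in \eqref{gap}. Points with $(Y-X,m-F(X))\in\cO_\Lambda$ may be omitted from the supremum.
\end{lemma}

\begin{proof}
Put $F^+(X)=\inf_\Sigma\{m+\cP^+_\Lambda(X-Y)\}$ and $F^-(X)=\sup_\Sigma\{m+\cP^-_\Lambda(X-Y)\}$. Subadditivity of $\cP^+_\Lambda$ gives $F^-\le F^+$. Hence both are finite, belong to $\cE_\Lambda$, and equal $m$ at $Y$. Take $\tilde F=\max\{F^-,\min\{F,F^+\}\}$. By \eqref{gap},
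\[
m+\cP_\Lambda^+(X-Y)-F(X)\ge c|X-Y|-|F(Y)-m|,
\]
and the left side is positive at the omitted points. The bound for $F^-$ is symmetric.
\end{proof}

We use the following standard facts \cite{CC,CCKS}. Problem \eqref{main} has a unique viscosity solution. It depends continuously, in the uniform norm, on $(F,f)\in\cE_\Lambda\times C(\overline{B_1})$, and it is twice differentiable almost everywhere.

We also use Savin's theorem \cite{Sav}. Let $G(X,x)$ be uniformly elliptic, with $G(0,x)=0$, and of class $C^2$ for $|X|\le\delta$. Then every viscosity solution of $G(D^2w,x)=0$ in $B_1$ with $|w|\le c$ satisfies $\|w\|_{C^{2,\beta}(B_{1/2})}\le\delta$. Here $c,\beta>0$ depend only on the ellipticity, on $\delta$ and on that $C^2$ norm.

\begin{lemma}\label{savin}
Let $F\in\cE_\Lambda$ and $f$ be smooth, and let $F(D^2u)=f$ in the viscosity sense.
\begin{enumerate}
\item[(i)] The function $u$ is smooth on a dense open set.
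\item[(ii)] Let $u$ be smooth near $\overline\Omega$, with $\Omega$ open and bounded. Let $F_n\in\cE_\Lambda$ equal $F$ on a fixed neighborhood of $D^2u(\overline\Omega)$. If $F_n(D^2v_n)=f$ and $v_n\to u$ uniformly, then $v_n\to u$ in $C^\infty_{\rm loc}(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), apply Savin's theorem to $v_n-u$ with $G=F_n(D^2u(x)+X)-f(x)$. Then use Schauder estimates and interpolation.

For (i), let $T$ be the second order expansion of $u$ at a point $x_0$ of twice differentiability, so that $F(D^2T)=f(x_0)$. The functions $w_r=r^{-2}(u-T)(x_0+r\,\cdot)$ tend to zero uniformly on $B_1$ and solve $F(D^2T+D^2w_r)=f(x_0+r\,\cdot)$. By the implicit function theorem, this equation also has smooth solutions $\phi_r\to0$ in $C^\infty(\overline{B_1})$. Apply Savin's theorem to $w_r-\phi_r$, and then Schauder estimates.
\end{proof}

\section{Transition Lemma}

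In this section and the next, $f=0$. We write $x=(z,t)$ with $z=(x_1,x_2)$, and split Hessians accordingly as $\left(\begin{smallmatrix}A&b\\b^T&h\end{smallmatrix}\right)$. Such a matrix is indefinite in each of the following cases:
\begin{equation}\label{crit}
A\text{ is indefinite};\qquad h=0\text{ and }b\ne0;\qquad\tr A=0\text{ and }(A,b)\ne0.
\end{equation}
Set $J=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and $K=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We also write $J$ for ${\rm diag}(1,-1,0)$. For $\zeta\in\mathbb C$ let
\[
[\zeta]=({\rm Re}\,\zeta)J+({\rm Im}\,\zeta)K,\qquad q_\zeta(z)=\tfrac12[\zeta]z\cdot z,\qquad q=q_1,\qquad\Pi(x)=x_1x_2x_3.
\]
By the second and first cases of \eqref{crit}, $\Pi-\Psi(z)$ is admissible for every smooth $\Psi$. By the third case, $q_{\gamma(t)}(z)$ is admissible for every injective immersed curve $\gamma$ in $\mathbb C$.

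A family of $2\times2$ matrices is a \emph{uniform saddle} if $A_{11}\ge0\ge A_{22}$ and $-\det A\ge c|A|^2$ with a single $c>0$. We will use repeatedly that
\begin{equation}\label{large}
\begin{gathered}
\text{if $A_n$ or $-A_n$ is a uniform saddle, $|A_n|\to\infty$ and $A_n'$ is bounded,}\\
\text{then $A_n-A_n'$ is indefinite for large $n$.}
\end{gathered}
\end{equation}

A smooth function $\Psi$ on $\R^2$ is a \emph{profile} if $\Psi(0)=0$, $D\Psi(0)=0$, $\liminf_{|p|\to\infty}|D^2\Psi|>0$, and
\begin{equation}\label{profile}
\min\{\Psi_{11},-\Psi_{22}\}\ge c|D^2\Psi|>0\quad\text{for }p\ne0.
\end{equation}
Sums of profiles are profiles. The matrices $S=D^2\Psi(p)+tK$ form a uniform saddle, with $|S|\asymp|D^2\Psi|+|t|$. The constants here depend only on the $c$ in \eqref{profile}.

The map $p\mapsto J(D\Psi(p)+tKp)$ has Jacobian with symmetric part ${\rm diag}(\Psi_{11},-\Psi_{22})$. It is therefore strictly monotone and coercive, hence a homeomorphism of $\R^2$. So we can define
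\[
\Psi^\sharp(z,t):=z\cdot p-\Psi(p)-tp_1p_2,\qquad\text{where } z=D\Psi(p)+tKp.
\]
For example, $(\theta q)^\sharp=q_{1/(\theta-it)}$ for $\theta>0$.

\begin{lemma}\label{legendre}
For a profile $\Psi$, the function $\Psi^\sharp$ is smooth and admissible on $\R^3\setminus\{0\}$, and on $\R^3$ if $D^2\Psi(0)\neq0$. Its block $A$ equals $S^{-1}$, and these blocks form a uniform saddle.
\end{lemma}

\begin{proof}
The function is smooth wherever $S\ne0$. We have $D\Psi^\sharp=(p,-p_1p_2)$ and $dz=S\,dp+\xi\,dt$ with $\xi=Kp$. So the Hessian is the quadratic form
\[
H(X,T)=S^{-1}(X-T\xi)\cdot(X-T\xi).
\]
It has signature $(+,0,-)$, and its kernel is spanned by $(\xi,1)$.

Consider two points, with Hessians $H$ and $\tilde H$. Suppose first that $\xi\ne\tilde\xi$. Choose a plane on which $H\ge0$ and a plane on which $\tilde H\le0$, in each case with equality only on the kernel. Then $H-\tilde H>0$ on the nonzero vectors common to the two planes. By symmetry $H-\tilde H$ is indefinite. If $\xi=\tilde\xi$, then $S^{-1}-\tilde S^{-1}=(\tilde t-t)S^{-1}K\tilde S^{-1}$ has negative determinant.

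Finally, in the variables $Y=X-T\xi$ and $T$, a directional derivative of $H$ equals $-S^{-1}\dot SS^{-1}Y\cdot Y-2T\,S^{-1}\dot\xi\cdot Y$. This is indefinite by \eqref{crit} if $\dot\xi\ne0$. Otherwise $\dot S=\dot tK$ with $\dot t\ne0$, and it is indefinite again.
\end{proof}

Fix an even integer $k\ge6$. For small $a>0$ the polynomial
\[
\psi(p)=p_1^k-p_2^k+a\,(p_1^2p_2^{k-2}-p_1^{k-2}p_2^2)
\]
is a profile. Indeed, the negative term of $\psi_{11}$ is dominated by $2ap_2^{k-2}$ near the $p_2$-axis and by $k(k-1)p_1^{k-2}$ elsewhere, and $\psi_{22}$ is symmetric.

\begin{lemma}\label{interp}
There is a profile $\Psi_*$ which equals $q$ for $|p|\ge1$ and a positive multiple of $\psi$ near $0$. In particular $|D^j\Psi_*|\le C_j|p|^{2-j}$.
\end{lemma}

\begin{proof}
For $\nu\in[2,k]$ let $\mathcal G_\nu$ consist of those $w\in C^\infty(\mathbb S^1)$ whose $\nu$-homogeneous extension is strictly convex in $p_1$ and strictly concave in $p_2$, in the sense of second derivatives on $\mathbb S^1$. This condition is convex in $w$ and open in $(\nu,w)\in\R\times C^2$. The set $\mathcal G_\nu$ is nonempty. To see this, take $\chi$ supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$, take $a$ small, and smooth the restriction to $\mathbb S^1$ of
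\[
|p_1|^\nu-|p_2|^\nu+a\big(\chi(p_1/p_2)p_1^2|p_2|^{\nu-2}-\chi(p_2/p_1)p_2^2|p_1|^{\nu-2}\big).
\]
A partition of unity in $\nu$ gives a smooth family $w_\nu\in\mathcal G_\nu$ with $w_2=q$ and $w_k=\psi$.

Let $\nu_0:\R\to[2,k]$ be smooth, equal to $k$ on $(-\infty,-1]$ and to $2$ on $[0,\infty)$. With $\ell=\log|p|$, put
\[
\Psi_*(p)=\exp\Big(\int_0^\ell\nu_0(\delta\ell')\,d\ell'\Big)\,w_{\nu_0(\delta\ell)}(p/|p|).
\]
At each point, $D^2\Psi_*$ is a positive multiple of the Hessian of the corresponding homogeneous function, up to a relative error $O(\delta)$. Take $\delta$ small.
\end{proof}

The next lemma joins the two model functions $P:=\Pi-\psi(z)$ and $\psi^\sharp$.

\begin{lemma}\label{transition}
There are $\lambda_0>0$ and an admissible $U\in C^\infty(\R^3\setminus\{0\})$ such that $U=P$ outside a compact set and $U=q+\lambda_0^2\psi^\sharp(z/\lambda_0,t)$ near $0$.
\end{lemma}

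\begin{proof}
\emph{Step 1: a family of curves.} Let $\chi_1,\chi_2$ be smooth, even, and nonincreasing on $[0,\infty)$. We require $\chi_1=1$ on $[0,1]$, $\chi_1'<0$ on $(1,4)$ and $\chi_1=0$ on $[4,\infty)$. We require $\chi_2=1$ on $[0,2]$ and $\chi_2=0$ on $[3,\infty)$. Let $\chi_3:[0,2]\to[0,1]$ be smooth, equal to $1$ on $[0,1]$, with $\chi_3(2)=0$. For $(\theta,t)\in[0,2]\times\R$ with $(\theta,t)\ne(0,0)$, set
\[
\gamma(\theta,t)=it+\chi_3(\theta)\Big\{\chi_1(t)+\chi_2(t)\Big(\frac1{\theta-it}-it\Big)\Big\}.
\]
Then $\gamma=it$ if $\theta=2$ or $|t|\ge4$, and $\gamma=1+1/(\theta-it)$ if $\theta,|t|\le1$.

Each $\gamma(\theta,\cdot)$ is an injective immersion. Since $\gamma(\theta,-t)=\overline{\gamma(\theta,t)}$ and ${\rm Im}\,\gamma$ has the sign of $t$, it suffices to consider $t\ge0$. The case $\chi_3(\theta)=0$ is clear. If $\theta>0$ and $\chi_3(\theta)>0$, then $\partial_t{\rm Re}\,\gamma<0$ on $(0,4)$ and $\partial_t{\rm Im}\,\gamma>0$ at $t=0$. If $\theta=0$, then $\gamma=1+i/t$ on $(0,1]$ and $\partial_t{\rm Re}\,\gamma<0$ on $(1,4)$. In both cases $\gamma=it$ for $t\ge4$, and the claim follows.

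\emph{Step 2: the function.} Let $\Theta:\R\to[0,2]$ be smooth, equal to $0$ on $(-\infty,-3]$ and to $2$ on $[-1,\infty)$. Put $\theta_\eps(r)=\Theta(\eps\log r)$, $r_\eps=e^{-3/\eps}$ and
\[
\Psi_\eps(p)=\theta_\eps(|p|)q(p)+\sqrt\eps\,r_\eps^2\,\Psi_*(p/r_\eps).
\]
For $|p|\ge r_\eps$ we have $D^2\Psi_\eps=(\theta_\eps+\sqrt\eps)J+O(\eps)$, and for $|p|\le r_\eps$ the first term vanishes. So for small $\eps$ the $\Psi_\eps$ are profiles, with a uniform constant in \eqref{profile}. Moreover
\begin{equation}\label{near}
D\Psi_\eps=\theta_\eps(|p|)Jp+O(\sqrt\eps|p|),\qquad D^2\Psi_\eps=\theta_\eps(|p|)J+O(\sqrt\eps).
\end{equation}
Let $\omega(\theta,t)$ be a cutoff supported in $\{\theta,|t|<1\}$ and equal to $1$ on $\{\theta,|t|\le\frac12\}$. With $\omega$ and $\gamma$ evaluated at $(\theta_\eps(|z|),t)$, define
\[
U_\eps=\omega\,(q+\Psi_\eps^\sharp)+(1-\omega)\,(q_\gamma(z)-\psi(z)).
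\]
This function is smooth off the origin. It equals $P$ if $|z|\ge e^{-1/\eps}$ or $|t|\ge4$. Near the origin it has the required form, because $\Psi_\eps$ is a multiple of $\psi$ near $0$. On the axis $\{z=0,\ t\ne0\}$ it has the same derivatives up to order three as $q_{\gamma(0,t)}(z)$, since the difference is $O(|z|^k)$.

Suppose that $\eps\to0$, $r\to0$ and $\theta_\eps(r)\to\theta$. Then $r^{-2}\Psi_\eps(r\,\cdot)\to\theta q$ in $C^3_{\rm loc}(\R^2\setminus\{0\})$. By the implicit function theorem, $r^{-2}\Psi_\eps^\sharp(rz,t)\to q_{1/(\theta-it)}(z)$ where $z\neq0$ and $(\theta,t)\ne(0,0)$. Hence
\begin{equation}\label{blow}
r^{-2}U_\eps(rz,t)\to q_{\gamma(\theta,t)}(z)\quad\text{in }C^3_{\rm loc}\big(\{z\ne0,\ (\theta,t)\ne(0,0)\}\big).
\end{equation}

\emph{Step 3: admissibility.} Suppose that $U_\eps$ has a bad pair for each $\eps$ in a sequence tending to $0$. After passing to a subsequence, each of the two sequences of points $(z,t)$ is of one of four types.
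\begin{itemize}
\item[(O)] $|(z,t)|\to\infty$. Here $U_\eps=P$, $-A$ is a uniform saddle, and $|A|\to\infty$.
\item[(R)] $(z,t)\to(z_*,t_*)$ with $z_*\ne0$. Here $U_\eps=P$.
\item[(T)] $z\to0$ and $(\theta_\eps(|z|),t)\to(\theta,t_*)\ne(0,0)$. By \eqref{blow} with $r=|z|$, or by the remark on the axis, $A\to[\gamma(\theta,t_*)]$, $b=O(|z|)$ and $h=O(|z|^2)$.
\item[(C)] $z\to0$ and $(\theta_\eps(|z|),t)\to(0,0)$. Here $U_\eps=q+\Psi_\eps^\sharp$ and $A=J+S^{-1}$.
\end{itemize}
In type (C) we have $\theta_\eps(|p|)\to0$. Otherwise \eqref{near} would give $|z|\asymp|p|$ along a subsequence, and so $\theta_\eps(|z|)-\theta_\eps(|p|)\to0$. Thus $S\to0$ and $|A|\to\infty$.

The combinations OO, OR, RR and CC are excluded because $P$ and $\Psi_\eps^\sharp$ are admissible. For OC, the diagonal entries of the difference of the blocks $A$ have opposite signs. The combinations OT, CT and CR are excluded by \eqref{large}. For RT, the difference of the Hessians tends to a matrix with $h=0$ and $b=Kz_*\ne0$.

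It remains to treat TT. Let the points be $(z,t)$ and $(\tilde z,\tilde t)$, with $r=|z|\ge|\tilde z|$. If $r=0$, use the admissibility of $q_{\gamma(0,t)}$. If $|\tilde z|/r$ stays away from $0$, use \eqref{blow} and Lemma \ref{limit}. If $|\tilde z|/r\to0$, multiply the difference of the Hessians on both sides by ${\rm diag}(1,1,1/r)$. A subsequence converges to a matrix with $\tr A=0$ and $b=[\partial_t\gamma]e\ne0$, where $e=\lim z/r$. This matrix is indefinite by \eqref{crit}.

All cases are contradictory, so we may take $U=U_\eps$ with $\eps$ small.
\end{proof}

\section{Growth of the Hessian}

Let $\chi\in C_c^\infty(\R;[0,1])$ equal $1$ near $0$, and set $\Psi_r=\psi+r^2\Psi_*(\cdot/r)$ for $0<r\le1$. We use three smooth functions on $\R^3$, for the entrance, for a drift, and for growth:
\[
V_e=q+\Pi-\eps_1\big(q+\chi(t)(\Psi_*(z)-q)\big),\qquad V_d=(q+\Psi_{r})^\sharp,\qquad V_g=(q+\Psi_1)^\sharp.
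\]
The differences of $D^2\Pi$ are traceless and have size $\sqrt2|x-y|$, while $D^3(V_e-\Pi)=O(\eps_1)$. We can therefore fix $\eps_1>0$ so that $V_e$ is admissible. The other two functions are admissible by Lemma \ref{legendre}.

To each of the three we attach the number $\lambda$ for which $\eps_1\Psi_*$, $\Psi_r$ or $\Psi_1$, respectively, equals $\lambda^2\psi(\cdot/\lambda)$ near $0$. For $\Psi_r$ we have $\lambda\asymp r$, the equality holds for $|p|\le c\lambda$, and
\begin{equation}\label{lower}
|D^2\Psi_r(p)|\ge c\min\{1,|p/\lambda|^{k-2}\}.
\end{equation}
Given a small $\eta>0$, choose the parameter $r\asymp\eta^{k-4}$ of $V_d$ so that $\lambda\lambda_0=\eta^{k-4}$. For each of the three functions put
\[
\tau=\eta^{k-2},\qquad\nu=\frac{\eta^{k-3}}{\lambda\lambda_0},\qquad\rho=(\eta\nu)^{k-2},\qquad\mu=(\eta/\nu)^{k-2}.
\]
Thus $\nu=\eta$ and $\mu=1$ for $V_d$. For $V_e$ and $V_g$ we have
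\begin{equation}\label{gain}
\rho\asymp\eta^{(k-2)^2},\qquad\mu\asymp\eta^{-(k-2)(k-4)}.
\end{equation}

\begin{lemma}\label{glue}
Let $\eta$ be small and $V\in\{V_e,V_d,V_g\}$. There are an open set $\cN$ and a compact set $\cK$, with $B_\rho\subset\cN\subset\cK\subset B_1$, having the following property. For each $V'\in\{V_d,V_g\}$ there is an admissible $W\in C^\infty(\R^3)$ with
\begin{gather}
W=V\ \text{ off }\cK,\qquad W=(1+\tau)q+\mu\rho^2V'(x/\rho)\ \text{ in }\cN,\label{W1}\\
W_{11},-W_{22}\le\tfrac54\ \text{ off }\cN,\qquad W_{11},-W_{22}\ge\tfrac12\ \text{ in }\cK.\label{W2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{The outer end.} Let $P_\eta(z,t)=\lambda^{-2}\eta^{-k}(V-q)(\lambda\eta z,\tau t)$. We claim that $P_\eta\to P$ in $C^3_{\rm loc}(\R^3)$ and that $-A_{P_\eta}$ is a uniform saddle. We also claim that $|A_{P_\eta}|\to\infty$ when $\eta\to0$ and $|x|\to\infty$. For $V_e$ all this is immediate from the formula.

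For $V=(q+\Psi_r)^\sharp$, on any compact set and for small $\eta$, the function $(\lambda\eta)^{-2}V(\lambda\eta z,\tau t)$ is the Legendre transform in $p$ of $q+\tau(\psi+tp_1p_2)$. This transform is smooth in $(z,t,\tau)$ and equals $q$ at $\tau=0$. Its $\tau$-derivative there is $-(\psi+tp_1p_2)|_{p=Jz}=P$. This proves the convergence.

Next write $S=J+S_0$ with $S_0=D^2\Psi_r(p)+\tau tK$. Then
\[
\tau A_{P_\eta}=S^{-1}-J=-S^{-1}S_0J.
\]
Since $S_{11}\ge1$ and $S_{22}\le-1$, we have $(S^{-1})_{11}\le1$ and $(S^{-1})_{22}\ge-1$. Both $S$ and $S_0$ are uniform saddles, and $|S|\asymp1+|S_0|$. Hence $-A_{P_\eta}$ is a uniform saddle and $\tau|A_{P_\eta}|\asymp\min\{1,|S_0|\}$. If $A_{P_\eta}$ stays bounded, then \eqref{lower} gives $|t|\le C$ and $|p|\le C\lambda\eta$, and so $|z|\le C$. The claim follows.

\emph{The inner end.} Let $M_0=q+\lambda_0^2\psi^\sharp(z/\lambda_0,t)$ and
\[
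M_\eta=q+\lambda_0^2\nu^kV'\Big(\frac z{\lambda_0\nu^{k-1}},\frac t{\nu^{k-2}}\Big)=q+\lambda_0^2\,\Phi^\sharp(z/\lambda_0,t).
\]
Here $V'=(q+\Psi_{r'})^\sharp$ and
\[
\Phi=\psi+\nu^{k-2}\big(q+(\nu r')^2\Psi_*(\cdot/(\nu r'))\big).
\]
As $\nu\le\eta$ and $r'\ge c\eta^{k-4}$, we have $\Phi-\psi=O(\nu^{k-3}/r')=O(\eta)$ in $C^3_{\rm loc}(\R^2)$. So $M_\eta\to M_0$ in $C^3_{\rm loc}(\R^3\setminus\{0\})$. The blocks $A_{M_\eta}-J=S^{-1}$ form a uniform saddle. They tend to infinity when $\eta\to0$ and $x\to0$, because monotonicity gives $|D\Phi(p)+tKp|\ge c|p|^{k-1}$, so that $p\to0$ and $S\to0$.

\emph{Gluing.} Choose $0<r_0<R/2$ with $U=M_0$ in $B_{2r_0}$ and $U=P$ off $B_R$. Let $\chi_a$ be a cutoff equal to $1$ on $B_a$ and supported in $B_{2a}$. Put
\[
U_\eta=U+(1-\chi_R)(P_\eta-P)+\chi_{r_0}(M_\eta-M_0).
\]
This function is smooth on $\R^3$, and it converges to $U$ in $C^3_{\rm loc}(\R^3\setminus\{0\})$.

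Suppose it has bad pairs as $\eta\to0$, and take their limits in $\R^3\cup\{\infty\}$. Two limits in $\R^3\setminus\{0\}$ contradict Lemma \ref{limit}. Two limits at $0$, or two at $\infty$, contradict the admissibility of $M_\eta$ or $P_\eta$. One limit in $\{0,\infty\}$ and one in $\R^3\setminus\{0\}$ contradict \eqref{large}. If the limits are $0$ and $\infty$, the diagonal entries of the difference of the blocks $A$ have opposite signs. So $U_\eta$ is admissible for small $\eta$.

Set $W=q+\lambda^2\eta^kU_\eta(z/(\lambda\eta),t/\tau)$. Let $\cN$ and $\cK$ be the images of $B_{r_0}$ and $\overline{B_{2R}}$ under $(z,t)\mapsto(\lambda\eta z,\tau t)$. The choice of $\nu$ gives $\lambda\eta\lambda_0\nu^{k-1}=\tau\nu^{k-2}=\rho$. This yields \eqref{W1} and, for small $\eta$, the inclusions. On $\cK\setminus\cN$ we have $A_W=J+O(\tau)$. Together with the signs of the diagonal entries found above, this gives \eqref{W2}.
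\end{proof}

We now iterate the lemma. The resulting function starts as a cubic, its Hessian then drifts at constant speed in $\log(1/|x|)$, and finally the Hessian grows like a power of $1/|x|$.

\begin{proposition}\label{model}
Let $\alpha\in(0,1)$. There exist constants $\Lambda_0,C_0>1$ and $\eps_0,\rho_0\in(0,\frac1{10})$, a closed convex cone $\cW\subset\cS$, and $\varphi\in C^\infty(\R^3\setminus\{0\})$ with $\varphi(\rho_0x)=\rho_0^2\varphi(x)$, such that the following hold.
\begin{enumerate}
\item[(a)] $J$ is interior to $\cW$, $X_{11}\ge0$ on $\cW$, and $\cW\setminus\{0\}\subset\cO_{\Lambda_0}$.
\item[(b)] If $|J'-J|\le\eps_0$, then $J'\in\cO_{\Lambda_0}$, and $\frac12\log(1/|x|)\,J'x\cdot x+\varphi$ is $\Lambda_0$-admissible on $\R^3\setminus\{0\}$.
\item[(c)] For all $N\ge C_0$ and $L>0$ there is a $\Lambda_0$-admissible $v\in C^\infty(\R^3)$ with
\[
|D^2v(x)-D^2v(y)|\ge|x-y|/C_0,\qquad[Dv]_{\alpha;B_{e^{-N}}}\ge L,
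\]
and
\[
\begin{array}{ll}
v=\Pi&\text{for }|x|\ge C_0,\\
|D^2v|\le C_0^2&\text{for }C_0^{-1}\le|x|\le C_0,\\
v=\log(1/|x|)\,q+\varphi&\text{for }e^{-N}\le|x|\le C_0^{-1},\\
D^2v\in(N-C_0)J+\cW&\text{for }|x|\le e^{-N}.
\end{array}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $k$ with $k-2>2/\alpha$. By \eqref{gain} we can fix $\eta$ so small that Lemma \ref{glue} applies, $\mu\ge1$ for all three functions, and $\mu\rho^{1-\alpha}>1$ for $V_g$. Constants may now depend on $\eta$.

Take a finite sequence $V_0,\dots,V_n$ consisting of $V_e$, then many copies of $V_d$, then many copies of $V_g$. Let $W_j$ be given by Lemma \ref{glue} for the pair $(V_j,V_{j+1})$, with parameters $\rho_j,\mu_j$ and sets $\cN^j,\cK^j$. Put
\[
\varrho_j=\prod_{i<j}\rho_i,\qquad m_j=\prod_{i<j}\mu_i,\qquad\kappa_j=(1+\tau)\sum_{i<j}m_i,
\]
and
\[
v=V_0+\sum_{j<n}m_j\varrho_j^2\,(W_j-V_j)(x/\varrho_j).
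\]
The sets $\cK_j=\varrho_j\cK^j$ and $\cN_j=\varrho_j\cN^j$ are nested: $\cK_0\supset\cN_0\supset\cK_1\supset\cdots$. We set $\cN_{-1}=\R^3$ and $\cK_n=\emptyset$. By \eqref{W1} and induction,
\begin{equation}\label{shell}
v=\kappa_jq+m_j\varrho_j^2\,W_j(x/\varrho_j)\quad\text{in }\cN_{j-1}\setminus\cK_{j+1}.
\end{equation}

Given two points $x,y$, let $j\le n-1$ be the largest index with $x,y\in\cN_{j-1}$. Suppose first that neither point lies in $\cK_{j+1}$. Only finitely many different functions $W_j$ occur in \eqref{shell}. For $j\ge1$ they are evaluated in a fixed ball, while $W_0-\Pi$ is a quadratic polynomial outside a compact set. By compactness, the pair is not $\Lambda$-bad for a uniform $\Lambda$, and $|D^2v(x)-D^2v(y)|\ge c|x-y|$.

Otherwise we may assume that $y\notin\cN_j$ and $x\in\cK_l\setminus\cK_{l+1}$ with $l>j$. Let $X=D^2v(x)-D^2v(y)$ and $m=m_j+\dots+m_l$. Since $m_i$ is nondecreasing, \eqref{W2} gives
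\[
\min\{X_{11},-X_{22}\}\ge\kappa_l+\tfrac12m_l-\kappa_j-\tfrac54m_j\ge\tfrac18m.
\]
The diagonal part of $X$ is $O(m)$. Hence $X$ belongs to
\[
\cW:=\{X:\ \min\{X_{11},-X_{22}\}\ge c_1|{\rm diag}\,X|\}
\]
for a fixed small $c_1$. Every element of $\cW$ is orthogonal to a diagonal matrix in a fixed class $\cA_\Lambda$, which gives (a). The off-diagonal part of $X$ is $-D^2\Pi(y)+O(m)$, so again $|X|\ge c|x-y|$. Thus $v$ is $\Lambda_1$-admissible, with $\Lambda_1$ independent of the sequence.

Let $\rho_0$ be the value of $\rho$ for $V_d$, and let $W$ correspond to $(V_d,V_d)$. By \eqref{W1}, the function
\[
v_0=V_d+\sum_{j\ge0}\rho_0^{2j}(W-V_d)(x/\rho_0^j)
\]
satisfies $v_0(x)=(1+\tau)q+\rho_0^2v_0(x/\rho_0)$ near $0$. So, near $0$, it is a positive multiple of $\log(1/|x|)q$ plus a function with the scaling required of $\varphi$. Throughout the drift stages, $v=\kappa_1q+m_1\varrho_1^2v_0(x/\varrho_1)$.

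We subtract $(1-\eps_1)q$ from $v$ and replace $v$ by $a^{-3}v(ax)$ with a suitable fixed $a>0$. If there are enough copies of $V_d$, this gives the first three lines of the table in (c).

For the last line, take the largest $j$ with $\overline{B_{e^{-N}}}\subset\cK_{j+1}$, and a point $y\in\cK_j\setminus\cN_j$. Then $|y|\asymp e^{-N}$, so $D^2v(y)=NJ+O(1)\in(N-C_0)J+\cW$. We showed above that $D^2v(x)-D^2v(y)\in\cW$ for $x\in\cK_{j+1}$.

In the innermost ball, $v$ is a rescaled copy of $V_g$ plus a quadratic polynomial. As $V_g$ is not quadratic, the seminorm of $Dv$ there is at least $c\,m_n\varrho_n^{1-\alpha}$. This exceeds $L$ if there are enough copies of $V_g$.

It remains to prove (b). The function $\log(1/|x|)q+\varphi$ is $\Lambda_1$-admissible on $\R^3\setminus\{0\}$, since on each compact set it is, after rescaling and adding a quadratic polynomial, a piece of some $v$. Let $\bar d$ be the distance on the cylinder with coordinates $(\log|x|,x/|x|)$. The Hessian differences of this function are at least $c\,\bar d(x,y)$. For bounded $\bar d$ this follows from periodicity and compactness, and for large $\bar d$ from the fact that they equal $\log(|y|/|x|)J+O(1)$. Replacing $J$ by $J'$ changes them by at most $C\eps_0\bar d(x,y)$. By \eqref{gap}, (b) holds for $\Lambda_0>\Lambda_1$ large and $\eps_0$ small.
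\end{proof}

\section{Insertion Lemma}

We fix $\alpha$ and the objects of Proposition \ref{model}.

\begin{lemma}\label{insert}
Let $\Lambda>\Lambda_0$ and $F\in\cE_{\Lambda'}$ with $\Lambda'<\Lambda$. Let $\Omega$ be a ball, $x_0\in\Omega$, and $u,f\in C^\infty(\overline\Omega)$. Assume that $F(D^2u)=f$ and that $D^2u:\overline\Omega\to\cS$ is an embedding. Then there is a closed set $Z\subset\cS$, meeting $D^2u(\overline\Omega)$ only at $D^2u(x_0)$, with the following property. For every small $\eps>0$ there are $\tilde u\in C^\infty(\overline\Omega)$ and $\tilde F\in\cE_\Lambda$ such that
\begin{enumerate}
\item[(i)] $(\tilde u,f)$ is $\Lambda$-admissible on $\overline\Omega$, and $\tilde F(D^2\tilde u)=f$;
\item[(ii)] $\tilde u=u$ off $B_\eps(x_0)$, and $[D\tilde u]_{\alpha;B_\eps(x_0)}>1/\eps$;
\item[(iii)] for $|X|\le1/\eps$ we have $|\tilde F(X)-F(X)|\le\eps$, and $\tilde F(X)=F(X)$ if also ${\rm dist}(X,Z)\ge\eps$.
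\end{enumerate}
In particular $\tilde u\to u$ uniformly as $\eps\to0$.
\end{lemma}

\begin{proof}
The last assertion follows from (iii) and the continuous dependence of solutions on the operator. Assume $x_0=0$, put $Q=D^2u(0)$, and let $T$ be the second order Taylor polynomial of $u$ at $0$. Fix $\Lambda_2$ with $\max\{\Lambda',\Lambda_0\}<\Lambda_2<\Lambda$. By \eqref{gap}, $(u,f)$ is $\Lambda_2$-admissible.

The directions of the nonzero traceless parts of $D^2u(y)-Q$ form a null subset of the unit sphere $\mathbb S^4$ of traceless matrices. Pick $D_0\in\mathbb S^4$ outside this set, and rotate coordinates so that $D_0$ is diagonal. Define
\[
Z=\{Q+\sigma D_0+\beta I:\ \sigma\ge0,\ \beta\in\R\}\cap\{F=f(0)\}.
\]
For each $\sigma$ exactly one $\beta$ occurs, so $Z$ meets $D^2u(\overline\Omega)$ only at $Q$.

Let $e_\vartheta=(\cos\vartheta,\sin\vartheta,0)$, $e_*=(0,0,1)$ and $Y_\vartheta=e_*\otimes e_\vartheta+e_\vartheta\otimes e_*$. These matrices are off-diagonal, have mean zero in $\vartheta$, and equal $R_\vartheta^TJR_\vartheta$ for a smooth periodic family of rotations $R_\vartheta$.

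Given $\eps$, let $b$ exceed $1/\eps$, $\sup|D^2u|+1$, and $2\sup|f|+\sup_{|X|\le1/\eps}|F(X)|$. Call $Y\in\cS$ \emph{remote} if $(Y-X,m)\in\cO_\Lambda$ whenever $|X|,|m|\le b$. This is an open condition. By \eqref{gap}, there is $\sigma_1$ such that
\begin{equation}\label{remote}
Y\text{ is remote if }|Y-Q|\ge\sigma_1\text{ and }\tr(a(Y-Q))=0\text{ for some }a\in\cA_{\Lambda_2}.
\end{equation}
We also fix $\eps'\ll\eps$, and a large $M$ depending on ${\rm Lip}\,f$, $C_0$, $\Lambda_0$ and $\Lambda_2$.

\medskip
\emph{Step 1: normalizing the cubic term.} We construct a smooth $u_1$ such that $(u_1,f)$ is $\Lambda_2$-admissible and
\begin{equation}\label{u1}
u_1=u\ \text{ off }B_{\eps'},\qquad|D^2u_1-Q|\le C\eps'\ \text{ in }B_{\eps'},\qquad u_1=T+M\Pi(R_0x)\ \text{ in }B_{r_1}
\end{equation}
for some $r_1<\eps'$. Here and below, the constants multiplying $\eps'$ do not depend on $\eps'$.

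Consider the pairs $(a,H)$, where $a$ is interior to $\cA_{\Lambda_2}$, $H$ is a cubic form, and $\tr(aD^2H(x))=Df(0)\cdot x$. They form an affine bundle with $7$-dimensional fibers over a convex set. Call $H$ degenerate if $\partial_eH=0$ for some $e\ne0$. For each direction $e$, such forms fill an affine subspace of dimension at most $2$ in each fiber. So the degenerate pairs form a closed semialgebraic set of codimension at least $3$, and its complement is path connected. For a nondegenerate pair, $(H,Df(0)\cdot x)$ is $\Lambda_2$-admissible.

The cubic Taylor term $H_0$ of $u$ is nondegenerate and satisfies $Df(0)\cdot x\le\cP^+_{\Lambda'}(D^2H_0(x))$. By the Hahn--Banach theorem it belongs to such a pair. So does $H_1=M\Pi\circ R_0$, with $a=I+O(1/M)$. Join them by a smooth path $H_\theta$, $0\le\theta\le1$, coming from nondegenerate pairs.

Let $\theta$ be a fixed smooth function of $\delta\log|x|$, equal to $0$ for $|x|\ge e^{-1/\delta}$ and to $1$ for $|x|\le e^{-2/\delta}$. Put
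\[
u_1=T+H_\theta(x)+(1-\theta)(u-T-H_0).
\]
Then $|D^2u_1(x)-Q|\le C|x|$ uniformly in $\delta$. As $\delta,r\to0$, subsequences of $r^{-3}(u_1-T)(rx)$ converge in $C^3_{\rm loc}(\R^3\setminus\{0\})$ to one of the forms $H_\theta$.

Suppose there are $\Lambda_2$-bad pairs $(x,y)$ as $\delta\to0$, with $|x|\le|y|$. If $y\not\to0$, their limit is a bad pair for $(u,f)$. If $y=0$, we have a bad pair for $(H_1,Df(0)\cdot x)$. Otherwise, rescaling by $r=|y|$ yields a bad pair for some $(H_\theta,Df(0)\cdot x)$; when $|x|/|y|\to0$ we use the bound on $D^2u_1-Q$ here. So \eqref{u1} and admissibility hold for small $\delta$.

\medskip
\emph{Step 2: a path of matrices.} We construct smooth $\Gamma:[0,\infty)\to\cS$ and $\vartheta:[0,\infty)\to\R$, and numbers $0<s_0<s_1$, with these properties.
\begin{enumerate}
\item[(P1)] $\Gamma(0)=Q$ and $|\Gamma'-Y_\vartheta|\le\eps_0$. On $[0,s_0]$ and on $[s_1,\infty)$, $\vartheta$ is constant and $\Gamma'=Y_\vartheta$. Also $\vartheta(0)=0$.
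\item[(P2)] $\Gamma(s)-\Gamma(\tilde s)\in\cO_\Lambda$ for $s\ne\tilde s$.
\item[(P3)] $(\Gamma(s)-D^2u_1(y),f(0)-f(y))\in\cO_\Lambda$ for $s>0$ and $y\in\overline\Omega$.
\item[(P4)] $\Gamma(s)$ is within $C\eps'$ of $Z$ for $s\le s_1$, and is remote for $s\ge s_1$.
\end{enumerate}

On a short interval $[0,\ell]$ let $\vartheta=0$. Let $\Gamma-Q$ be off-diagonal there, with $|\Gamma'-Y_0|\le\eps_0$, and with $\Gamma'=Y_0$ near both ends. We check (P3) on this interval, even with $\Lambda_2$ in place of $\Lambda$. For $y\in B_{r_1}$ the matrix $\Gamma(s)-D^2u_1(y)$ is traceless. Its norm is at least $c(s+M|y|)$, because $J$ is orthogonal to the range of $D^2\Pi$. Since $M$ is large, the claim holds for these $y$. For $y\notin B_{r_1}$ it holds by the admissibility of $(u_1,f)$, if $\ell<\eps'$ is small.

The matrix $Y=\Gamma(\ell)-Q$ can be chosen freely in a small open set of off-diagonal matrices. Let $D$ be a diagonal traceless unit matrix with $|D-D_0|\le\eps'/\sigma_1$. Consider the map sending $y$ to the off-diagonal part of $D^2u_1(y)-Q$ together with the direction of its traceless diagonal part, where the latter is nonzero. It is a smooth map from a $3$-manifold to $\R^3\times\mathbb S^1$, so its image is null. We choose $(Y,D)$ outside this image.

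Apply Lemma \ref{extend}, with constant $\Lambda_2$, to the points $(D^2u_1(y),f(y))$ and $(Q+Y,f(0))$. We obtain $F_2\in\cE_{\Lambda_2}$ with $|F_2-F|\le C\eps'$. For $0\le\sigma\le\sigma_1$ define $\beta(\sigma)$ by
\[
F_2(\Gamma_0(\sigma))=f(0),\qquad\Gamma_0(\sigma)=Q+Y+\sigma D+\beta(\sigma)I.
\]
Then $\beta(0)=0$, and $\Gamma_0$ lies within $C\eps'$ of $Z$. By the choice of $(Y,D)$, the curve $\Gamma_0$ misses $D^2u_1(\overline\Omega)$. As $F_2\in\cE_{\Lambda_2}$, all points of $\Gamma_0$ therefore satisfy the condition in (P3). By compactness, so do all points close enough to $\Gamma_0$.

The difference quotients of $\beta$ lie in the compact interval
\[
\mathcal T=\{\beta':\ \cP^-_{\Lambda_2}(D+\beta'I)\le0\le\cP^+_{\Lambda_2}(D+\beta'I)\}.
\]
Approximate $\beta$ uniformly by a smooth $\tilde\beta$ with $\tilde\beta(0)=0$ and derivative in $\mathcal T$. Let $\sigma(s)$ be smooth, equal to $0$ for $s\le\ell$, strictly increasing on $[\ell,s_1]$, and equal to $\sigma_1$ afterwards. We take $s_1$ so large that $\sigma'$ is as small as we need. For $s\ge\ell$ set
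\[
\Gamma(s)=Q+Y+\sigma(s)D+\tilde\beta(\sigma(s))I+\int_\ell^sY_{\vartheta(s')}\,ds'.
\]
Here $\vartheta$ is smooth and constant for $s\ge s_1$. On $[\ell,s_1]$ it has derivative $1/\eps''$, except on two end intervals of length $\eps''$. The integral is then $O(\eps'')$ on $[\ell,s_1]$. So for small $\eps''$ and a good approximation $\tilde\beta$, we get (P1), and we get (P3) and (P4) for $s\le s_1$.

Every chord of $\Gamma$ is nonzero, and its diagonal part is a multiple of $D+\beta'I$ with $\beta'\in\mathcal T$. This diagonal part is orthogonal to some $a\in\cA_{\Lambda_2}$. We may replace $a$ by its own diagonal part, which is again in $\cA_{\Lambda_2}$. Then $a$ is orthogonal to the whole chord. This proves (P2). By \eqref{remote}, it also proves (P4), and hence (P3), for $s\ge s_1$.

\medskip
\emph{Step 3: following the path.} Extend $\Gamma$ linearly and $\vartheta$ by zero to $s<0$. Write $Y_*$ and $R_*$ for the final values of $Y_\vartheta$ and $R_\vartheta$, and put $\cW_*=R_*^T\cW R_*$. Let $b_1=b+1+\max_{[0,s_1]}|\Gamma|$. Since $Y_*$ is interior to $\cW_*$, for large $s_2>s_1$ we have
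\begin{equation}\label{s2}
\Gamma(s_2)-X\in(\tfrac12s_2+1)Y_*+\cW_*\quad\text{for }|X|\le b_1.
\end{equation}
Elements of $\frac12s_2Y_*+\cW_*$ have norm at least $s_2/2$ and lie in $\cO_{\Lambda_0}$. By \eqref{gap} we can fix $s_2$ so large that, paired with any $|m|\le b$, they lie in $\cO_\Lambda$.

For small $\delta>0$ let $\varrho=\delta/M$ and $s=s(x)=\delta\log(\varrho/|x|)$. Take $v$ from Proposition \ref{model}, with $N=s_2/\delta$ and an arbitrary $L$. Define $\tilde u=u_1$ off $B_{r_1}$, and in $B_{r_1}$ define
\[
\tilde u=T+\delta\varrho^2v\big(R_{\vartheta(s)}x/\varrho\big)+\tfrac12\big(\Gamma(s)-Q-sY_{\vartheta(s)}\big)x\cdot x.
\]
In each of the regions $s\le s_0$ and $s\ge s_1$, this is a rotated and rescaled copy of $v$ plus a quadratic polynomial. It agrees with $u_1$ for $|x|\ge C_0\varrho$, so $\tilde u$ is smooth. Property (ii) holds once $L$ is large depending on $\delta$. All estimates below are independent of $L$.

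For $\delta\log C_0\le s\le s_2$ we have, up to an affine function,
\begin{equation}\label{tube}
\tilde u=\tfrac12\Gamma(s)x\cdot x+\delta\varrho^2\varphi\big(R_{\vartheta(s)}x/\varrho\big).
\end{equation}
Hence
\begin{equation}\label{tubeH}
D^2\tilde u(x)=\Gamma(s(x))+O(\delta)\quad\text{if }|x|\le C_0\varrho\text{ and }s(x)\le s_2.
\end{equation}
If $s(x)\ge s_2$, then $D^2\tilde u(x)\in\Gamma(s_2)-C_0\delta Y_*+\cW_*$. For small $\delta$, \eqref{s2} then gives
\begin{equation}\label{far}
(D^2\tilde u(x)-X,m)\in\cO_\Lambda\quad\text{if }s(x)\ge s_2,\ |X|\le b_1,\ |m|\le b.
\end{equation}

\medskip
\emph{Step 4: admissibility.} Suppose that $(\tilde u,f)$ has $\Lambda$-bad pairs $(x,y)$, with $|x|\le|y|$, along a sequence $\delta\to0$. We may assume that $x$ and $y$ converge, and that $s(x)\to s_x$ and $s(y)\to s_y$ with $0\le s_y\le s_x\le\infty$. After passing to a subsequence, one of the following cases occurs.

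\emph{Case 1: $s_y>s_1$, or $y\to0$ and $s_x<s_0$.} Both points lie in a region where $\tilde u$ is a copy of $v$. The difference of the Hessians lies in $\cO_{\Lambda_0}$ and has norm at least $M|x-y|/C_0$. The same holds for directional derivatives. Since $M$ is large compared with ${\rm Lip}\,f$, \eqref{gap} shows that the pair is not bad.

\emph{Case 2: $s_y\le s_1$ and $s(x)>s_2$.} Then $|D^2\tilde u(y)|\le b_1$, and \eqref{far} applies.

In the remaining cases $s(x)\le s_2$.

\emph{Case 3: $y\not\to0$.} If $x\not\to0$, we contradict the admissibility of $(u_1,f)$. If $x\to0$, then $D^2\tilde u(x)\to\Gamma(s_x)$. This contradicts (P3) if $s_x>0$, and the admissibility of $(u_1,f)$ if $s_x=0$.

\emph{Case 4: $y\to0$ and $s_x>s_y$.} The difference of the Hessians tends to $\Gamma(s_x)-\Gamma(s_y)$, and $f(x)-f(y)\to0$. This contradicts (P2).

\emph{Case 5: $s_x=s_y=\bar s\in[s_0,s_1]$.} Here $|y|/\delta\to0$. Suppose that $|y|/|x|\to\infty$. Divide the differences by $s(x)-s(y)$, which is much larger than $\delta$. By \eqref{tubeH} they tend to $(\Gamma'(\bar s),0)$, and this lies in $\cO_{\Lambda_0}$ by (P1) and Proposition \ref{model}(b).

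If instead $|y|/|x|$ stays bounded, choose $r\in\varrho\rho_0^{\mathbb Z}$ with $r\asymp|y|$. By \eqref{tube}, after subtracting quadratic polynomials, the functions $\delta^{-1}r^{-2}\tilde u(r\xi)$ converge in $C^3_{\rm loc}(\R^3\setminus\{0\})$ to
\[
\tfrac12\log(1/|\xi|)\,\Gamma'(\bar s)\xi\cdot\xi+\varphi(R_{\vartheta(\bar s)}\xi).
\]
At the same time $\delta^{-1}(f(r\xi)-f(0))\to0$ in $C^1_{\rm loc}$. Lemma \ref{limit} now contradicts Proposition \ref{model}(b).

Thus $(\tilde u,f)$ is $\Lambda$-admissible for small $\delta$.

\medskip
\emph{Step 5: the operator.} Apply Lemma \ref{extend} to $F$ and $\Sigma=\{(D^2\tilde u(x),f(x)):x\in\overline\Omega\}$. This gives (i). By \eqref{u1}, (P4), \eqref{tubeH} and \eqref{far}, for small $\delta$ each $(Y,m)\in\Sigma$ is of one of three kinds:
\begin{itemize}
\item $F(Y)=m$;
\item $Y$ is remote;
\item ${\rm dist}(Y,Z)+|m-f(0)|\le C\eps'$.
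\end{itemize}
For $|X|\le1/\eps$, only the third kind contributes to \eqref{close}, and for it $|F(Y)-m|\le C\eps'$. Since $\eps'\ll\eps$, property (iii) follows.
\end{proof}

\section{Failure of $C^{1,\alpha}$ Regularity}

\begin{theorem}\label{generic}
Let $\alpha\in(0,1)$, $\Lambda>\Lambda_0(\alpha)$ and $g\in C(\partial B_1)$, where $B_1\subset\R^3$. Consider the pairs $(F,f)\in\cE_\Lambda\times C^\infty(\overline{B_1})$ for which the viscosity solution of \eqref{main} belongs to $C^{1,\alpha}(B)$ for no ball $B\subset B_1$. These pairs form a dense $G_\delta$ set. Consequently, for a residual set of $F\in\cE_\Lambda$, this property holds for a residual set of $f\in C^\infty(\overline{B_1})$.
\end{theorem}

\begin{proof}
For a ball $B\Subset B_1$ with rational center and radius, and for $L\in\mathbb N$, let $\mathcal U_{B,L}$ be the set of $(F,f)$ whose solution satisfies $[Du]_{\alpha;B}>L$. This set is open, by continuous dependence. By the theorems of Baire and Kuratowski--Ulam, it suffices to show that it is dense.

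Fix $(F,f)$. After mollifying $F$ and taking a convex combination with the trace, we may assume that $F$ is smooth and $F\in\cE_{\Lambda'}$ with $\Lambda'<\Lambda$. By Lemma \ref{savin}(i), the solution $u$ is smooth near some $x_0\in B$. Add to $u$ a small cubic form centered at $x_0$, multiplied by a cutoff. This changes $f=F(D^2u)$ by a small smooth function, and we can arrange that the cubic Taylor term of $u$ at $x_0$ is nondegenerate. Then $D^2u$ is an embedding of the closure of some ball $\Omega=B_{4r}(x_0)\Subset B$.

Let $\tilde u_n$ and $F_n$ be given by Lemma \ref{insert} with $\eps=1/n$. Let $v_n$ solve \eqref{main} with data $(F_n,f,g)$. Since $F_n\to F$ locally uniformly, $v_n\to u$ uniformly.

Let $\Omega'=\Omega\setminus\overline{B_r(x_0)}$. The compact set $D^2u(\overline{\Omega'})$ is disjoint from $Z$. So for large $n$, $F_n=F$ on a fixed neighborhood of it. Lemma \ref{savin}(ii) gives $v_n\to u$ in $C^\infty_{\rm loc}(\Omega')$.

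Take a cutoff $\chi$ equal to $1$ on $B_{2r}(x_0)$ and supported in $B_{3r}(x_0)$. Put
\[
u_n=v_n+\chi\,(\tilde u_n-v_n).
\]
This function has boundary values $g$, and it solves $F_n(D^2u_n)=f_n$ in the viscosity sense. Here $f_n=f$ outside the annulus $B_{3r}(x_0)\setminus B_{2r}(x_0)$. Near this annulus $\tilde u_n=u$, so $f_n=F(D^2u_n)\to f$ in $C^\infty$. Thus $(F_n,f_n)\to(F,f)$. Since $[Du_n]_{\alpha;B}>n$, these pairs lie in $\mathcal U_{B,L}$ for large $n$.
\end{proof}

\begin{theorem}\label{prescribed}
Let $\alpha\in(0,1)$ and $\Lambda>\Lambda_0(\alpha)$, and let $E\subset\overline{B_1}\subset\R^3$ be closed. There are $F\in\cE_\Lambda$ and a viscosity solution $u$ of $F(D^2u)=0$ in $B_2$ such that $u\in C^\infty(B_2\setminus E)$ and $u\notin C^{1,\alpha}(B)$ for every open ball $B$ that meets $E$.
\end{theorem}

\begin{proof}
We may assume $E\neq\emptyset$. Choose points $x_j\in E$ such that every tail of the sequence is dense in $E$. Start with $u_0=\Pi$, which is $\Lambda$-admissible on $\overline{B_2}$.

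Suppose that $u_{j-1}$ is smooth and $\Lambda$-admissible on $\overline{B_2}$. By Lemmas \ref{limit} and \ref{extend}, it solves $G(D^2u_{j-1})=0$ for some $G\in\cE_{\Lambda'}$ with $\Lambda'<\Lambda$. Lemma \ref{insert}, applied at $x_j$ with some $\eps_j<\frac1{2j}$, gives a $\Lambda$-admissible $u_j$ and $F_j\in\cE_\Lambda$ with
\[
F_j(D^2u_j)=0,\qquad[Du_j]_{\alpha;B_{\eps_j}(x_j)}>j.
\]
The last inequality survives small uniform perturbations. So we can choose the $\eps_j$ successively so small that $u_j$ converges uniformly to some $u$ with $[Du]_{\alpha;B_{\eps_j}(x_j)}>j$ for every $j$. Each point outside $E$ has a neighborhood that meets only finitely many of these balls, and $u$ is smooth there.

All the $F_j$ vanish at $D^2\Pi(y)$, for any fixed $y\in\partial B_2$. Hence a subsequence converges locally uniformly to some $F\in\cE_\Lambda$. By the stability of viscosity solutions, $F(D^2u)=0$.
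\end{proof}

\begin{corollary}\label{nonlocal}
Let $d\ge3$ and $\alpha\in(0,1)$. There is a uniformly elliptic $F$ for which $F(D^2u)=0$ has a viscosity solution in $B_1\subset\R^d$ that is not $C^{1,\alpha}$ in any ball. For each $\sigma\in(0,1)$, the same is true of the integro-PDE
\[
-F(D^2u)+(-\Delta)^{\sigma/2}u=f\quad\text{in }B_1,
\]
for some $f\in C^{1-\sigma}(\R^d)$, with a compactly supported Lipschitz solution $u$.
\end{corollary}

\begin{proof}
Take $E=\overline{B_1}$ in Theorem \ref{prescribed}. Regard $u$ as a function of $d$ variables, and add to $F$ the Laplacian in the new variables. The smooth approximations $u_j$ show that $u$ is still a solution.

For the second claim, multiply $u$ by a cutoff that equals $1$ on $B_{3/2}$ and is supported in $B_2$. By the interior $C^{1,\alpha_0}$ estimate the product is Lipschitz, so $f:=(-\Delta)^{\sigma/2}u\in C^{1-\sigma}$. If a test function $\phi$ touches $u$ globally from above at a point of $B_1$, then $F(D^2\phi)\ge0$ and $(-\Delta)^{\sigma/2}\phi\le f$ at that point. Test functions from below give the opposite inequalities.
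\end{proof}

\end{document}
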